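\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tA}{\mathsf{A}}
\newcommand{\tB}{\mathsf{B}}
\newcommand{\tC}{\mathsf{C}}
\newcommand{\tI}{\mathsf{I}}
\newcommand{\tM}{\mathsf{M}}

\title{Tight bounds for critical edge sets in vertex-critical graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A graph is \emph{$k$-vertex-critical} if its chromatic number is $k$ and drops whenever a vertex is deleted. Dirac conjectured in 1970 that for each $k\ge4$ some such graph keeps its chromatic number whenever a single edge is deleted. More generally, let $f_k(n)$ be the largest $r$ for which some $k$-vertex-critical graph on $n$ vertices stays $k$-chromatic after the deletion of any $r$ edges. Erd\H{o}s asked whether $f_k(n)$ tends to infinity, and how fast. Skottova and Steiner proved $f_k(n)=\Omega(n^{1/3})$ for $k\ge5$, and $f_k(n)\le n/(\log n)^{\Omega(1)}$ for $k\ge4$.

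We determine the order of growth in all cases: for every $k\ge4$ and all sufficiently large $n$,
$$f_k(n)=\Theta\left(\frac1k\, n^{1-\frac1{k-2}}\right),$$
with absolute implied constants. In particular $f_4(n)=\Theta(\sqrt n)$, which contains the case $k=4$ of Dirac's conjecture and of Erd\H{o}s's problem. The lower bound comes from a blow-up of four tree-like gadgets, each of which makes the vertices of the next one critical. The upper bound combines random sampling with a hypergraph inequality of Lov\'asz.
\end{abstract}

\maketitle

\section{Introduction}

Every graph of chromatic number $k$ contains a minimal induced subgraph of chromatic number $k$, and many coloring problems reduce to understanding these minimal graphs. Formally, a graph $G$ is \emph{$k$-vertex-critical} if $\chi(G)=k$ and $\chi(G-v)=k-1$ for all $v\in V(G)$. A set $R$ of edges is \emph{critical} if $\chi(G-R)<\chi(G)$. This paper concerns how large the smallest critical edge set of a vertex-critical graph can be. Following~\cite{SS}, a \emph{$(k,r)$-graph} is a $k$-vertex-critical graph all of whose critical edge sets have more than $r$ elements.

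The $3$-vertex-critical graphs are the odd cycles, so there is no $(3,1)$-graph. In 1970 Dirac (see~\cite{Erdos}) conjectured that $(k,1)$-graphs exist for all $k\ge4$. Brown~\cite{Brown} found one for $k=5$, Lattanzio~\cite{Lattanzio} whenever $k-1$ is composite, and Jensen~\cite{Jensen} for all $k\ge5$. For $k=4$, Jensen and Siggers~\cite{JS} constructed vertex-critical graphs with an arbitrarily small proportion of critical edges. Recently Ferudun~\cite{Ferudun}, who records this case as open in June 2026, obtained restrictions on $6$-regular $(4,1)$-graphs.

Erd\H{o}s asked whether $(k,r)$-graphs exist for all $k\ge4$ and $r\ge1$ (Problem 944 in~\cite{Bloom}), and he also posed a quantitative version. Write $f_k(n)$ for the largest $r\ge 1$ such that a $(k,r)$-graph of order $n$ exists, and put $f_k(n):=0$ if there is no such $r$.

\begin{problem}[Erd\H{o}s~\cite{Erdos}]\label{prob}
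Let $k\ge4$. Does $f_k(n)$ tend to infinity with $n$? If so, how fast does it grow?
\end{problem}

Martinsson and Steiner~\cite{MS} showed that $(k,r)$-graphs exist when $k$ is large in terms of $r$. The best previous bounds known to us are those of Skottova and Steiner~\cite{SS}. For each $k\ge5$ they proved $f_k(n)=\Omega(n^{1/3})$, and $f_k(n)=\Omega(n^{1/2})$ along an infinite sequence of orders. For each $k\geq4$ they proved $f_k(n)=O(n/(\log n)^c)$, with an absolute constant $c>0$. They left open both the case $k=4$ and the true order of growth.

\medskip
\paragraph*{\textbf{Our results.}}
We answer both questions in Problem~\ref{prob} for every $k\ge4$. Our main result is the following lower bound.

\begin{theorem}\label{thm:lower}
For every $k\ge4$ and every $n$ that is sufficiently large in terms of $k$,
$$f_k(n)\ge\frac{1}{18(k-2)}\,n^{1-\frac1{k-2}}.$$
\end{theorem}

It is tight up to a factor that depends on neither $n$ nor $k$.

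\begin{theorem}\label{thm:upper}
For every $k\ge4$ and every $n\geq 1$,
$$f_k(n)\le\frac{5}{k-2}\,n^{1-\frac1{k-2}}.$$
\end{theorem}

Thus $f_4(n)=\Theta(n^{1/2})$, $f_5(n)=\Theta(n^{2/3})$, $f_6(n)=\Theta(n^{3/4})$, and so on. Theorem~\ref{thm:lower} also answers the existence questions of Dirac and Erd\H{o}s in their full range.\footnote{We recall informal announcements of computer-assisted solutions to the existence questions for $k=4$, attributed to Chan and to Kitamura for $r=1$, and to Kruer and Kohlmeyer for general $r$. We have not been able to confirm them and use nothing from them. We claim no priority for existence alone.}

\begin{corollary}
For all $k\ge4$ and $r\ge1$ there are $(k,r)$-graphs of every sufficiently large order.
\end{corollary}

Our proofs are self-contained and do not use the circulant graphs of~\cite{Jensen,SS}, but they draw on several classical ideas. Adding a vertex for each transversal of a family of sets goes back to Zykov~\cite{Zykov}. Critical graphs in which a small set of vertices controls a very large independent set were studied by Brown and Moon~\cite{BM}, Simonovits~\cite{Sim} and Lov\'asz~\cite{Lov73}, and the exponent $\frac1{k-2}$ already appears in Lov\'asz's work on that problem. The new difficulty is that the controlling vertices must be duplicated many times to withstand edge deletions, and every duplicate must then be made critical too.

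\medskip
\paragraph*{\textbf{Notation.}}
Throughout, $k\ge4$ is fixed, and
$$q:=k-1\ge3,\qquad d:=k-2\ge2.$$
We write $[a,b]:=\{a,\dots,b\}$. A \emph{coloring} is any map from a vertex set to $[1,q]$. It is \emph{proper} if no edge is monochromatic. A \emph{tuple} is a sequence of $q$ distinct vertices, which we also treat as a set. A tuple or $q$-set is \emph{rainbow} if it receives all $q$ colors. For a function $\mu$ and a set $T$ we put $\mu(T):=\sum_{y\in T}\mu(y)$. Logarithms without a base are natural. In the proofs, asymptotic notation refers to $n\to\infty$, and its constants may depend on $k$.

\medskip
\paragraph*{\textbf{Organization.}}
In Section~\ref{sec:deduce} we introduce \emph{templates} and turn them into $(k,r)$-graphs. This reduces Theorem~\ref{thm:lower} to the existence of suitable templates, stated as Theorem~\ref{thm:template}. Section~\ref{sec:upper} contains the short proof of Theorem~\ref{thm:upper}. The templates are constructed in Section~\ref{sec:main}, and Section~\ref{sec:conc} discusses what remains open.

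\section{Proof of Theorem~\ref{thm:lower}, assuming Theorem~\ref{thm:template}}\label{sec:deduce}

We will replace each vertex of a small graph $H$ by many clones. Clones with equal neighborhoods cannot be critical, so each clone also receives its own set of additional neighbors. The next definition lists what we need for this to work.

\begin{definition}\label{def:template}
Consider a graph $H$, an induced subgraph $F$ of $H$ called the \emph{core}, and a finite set $J$ of \emph{tests}. Suppose that each test $j\in J$ comes with
\begin{itemize}
\item a non-empty \emph{target} $T_j\subseteq V(H)$,
\item non-empty sets $X_{j,1},\dots,X_{j,q}\subseteq V(H)\setminus(V(F)\cup T_j)$, whose elements are its \emph{probes}, and
\item a color $\alpha_j$ with $|X_{j,\alpha_j}|=1$,
\end{itemize}
such that the targets partition $V(H)$ and all the sets $X_{j,s}$ are pairwise disjoint. The elements of $X_{j,1}\times\dots\times X_{j,q}$ are the \emph{transversals} of $j$. Put $X_j:=\bigcup_sX_{j,s}$ and $E_j:=\{xy\mid x\in X_j,\ y\in T_j\}$. For $i\in J$, let $H_i$ be obtained from $H$ by adding the edges of $E_j$ for all $j\ne i$.

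These data form a \emph{template} if the following hold.
\begin{enumerate}
\item[(T1)] The sets $E(H)$ and $E_j$ $(j\in J)$ are pairwise disjoint.
\item[(T2)] In every proper coloring of $H$, some test has a rainbow transversal.
\item[(T3)] For every $i\in J$ and every transversal $(x_1,\dots,x_q)$ of $i$, there is a proper coloring $\psi$ of $H_i$ that gives $x_s$ color $s$ for all $s$, gives all other vertices of $X_i$ color $\alpha_i$, and satisfies one of the following.
\begin{enumerate}
\item[(a)] No vertex of $T_i$ has color $\alpha_i$, and every $H_i$-neighbor of a vertex of $T_i$ has color $\alpha_i$.
\item[(b)] $|T_i|=1$, and there is a set $K$ with $T_i\subseteq K\subseteq V(F)$ such that no vertex of $K$ has color $\alpha_i$, while every vertex outside $K$ with an $H_i$-neighbor in $K$ has color $\alpha_i$.
\end{enumerate}
\end{enumerate}
For a positive integer $t$, a \emph{$t$-weighting} of the template is a map $\mu:V(H)\to\mathbb N$ such that $\mu=t$ on the core, $\mu\ge t$ on the probes, $\mu\ge\sqrt t$ everywhere, and
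\begin{equation}\label{eq:capacity}
\mu(T_j)\le\prod_{s=1}^q|X_{j,s}|\qquad\text{for all }j\in J.
\end{equation}
\end{definition}

\begin{lemma}[Blow-up]\label{lem:blowup}
If $t\ge2$ and some template has a $t$-weighting $\mu$, then there is a $(k,t-1)$-graph of order $\mu(V(H))$.
\end{lemma}

\begin{proof}
The vertices of our graph $G$ are the pairs $(y,\ell)$ with $y\in V(H)$ and $\ell\in[1,\mu(y)]$. We call $(y,\ell)$ a \emph{clone} of $y$. For each edge $yy'$ of $F$, join $(y,\ell)$ to $(y',\ell)$ for all $\ell\in[1,t]$. This creates $t$ disjoint copies of $F$. For every other edge $yy'$ of $H$, join all clones of $y$ to all clones of $y'$. We call the edges defined so far \emph{ordinary}.

Let $W_j$ be the set of clones of vertices of $T_j$. A \emph{box} of $j$ is a product $B_1\times\dots\times B_q$ with $\emptyset\neq B_s\subseteq X_{j,s}$. A box with more than one element can be split into two boxes. By~\eqref{eq:capacity}, we can therefore partition the transversals of $j$ into exactly $|W_j|$ boxes
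$$B(v)=B_1(v)\times\dots\times B_q(v),\qquad v\in W_j.$$
Join each $v\in W_j$ to all clones of all vertices of $B_1(v)\cup\dots\cup B_q(v)$, and call these edges \emph{$j$-edges}. This completes the definition of $G$. By (T1), every edge of $G$ is created in exactly one way.

\smallskip
We first show that every coloring $c$ of $G$ has at least $t$ monochromatic edges. Choose one of the $t$ copies of $F$, and one clone of each vertex outside $F$, uniformly and independently. Let $\iota(y)$ denote the chosen clone of $y\in V(H)$. An ordinary edge is \emph{caught} if both its ends are chosen. A $j$-edge is \emph{caught} if its end outside $W_j$ is chosen. The conditions on $\mu$ ensure that each edge is caught with probability at most $1/t$.

On the other hand, some monochromatic edge is always caught. This is clear if $c\circ\iota$ is not a proper coloring of $H$. Otherwise, by (T2), some test $j$ has a transversal $(x_1,\dots,x_q)$ that is rainbow under $c\circ\iota$. It lies in $B(v)$ for some $v\in W_j$. The $q$ edges $v\iota(x_s)$ are then all caught, and one of them is monochromatic. Taking expectations shows that $c$ has at least $t$ monochromatic edges. Hence $\chi(G-R)\ge k$ whenever $|R|\le t-1$.

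\smallskip
It remains to color $G-v$ properly for each vertex $v$; this also gives $\chi(G)=k$. Let $v\in W_i$, choose $(x_1,\dots,x_q)\in B(v)$, and take $\psi$ from (T3). Give every clone the color of its original under $\psi$. As $\psi$ is proper on $H_i$, only $i$-edges can be monochromatic.

For each $u\in W_i\setminus\{v\}$ we have $(x_1,\dots,x_q)\notin B(u)$, so there is a color $s(u)$ with $x_{s(u)}\notin B_{s(u)}(u)$. Since $|X_{i,\alpha_i}|=1$, we have $s(u)\ne\alpha_i$. Thus $x_{s(u)}$ is the only vertex of $X_i$ of color $s(u)$, and no $i$-edge joins $u$ to a vertex of that color.

In case (a), recolor each $u\in W_i\setminus\{v\}$ with $s(u)$. Apart from $i$-edges, all edges at $u$ lead to vertices outside $W_i$ of color $\alpha_i$, so the result is a proper coloring of $G-v$.

In case (b), each copy of $K$ contains exactly one vertex $u$ of $W_i$. If $u\ne v$, exchange the current color of $u$ with $s(u)$ throughout that copy. Edges inside a copy of $K$ stay properly colored. Apart from $i$-edges, all edges leaving it lead to vertices of color $\alpha_i$, and no exchange involves that color. The only $i$-edges meeting the copy are those at $u$, and no clone of a probe is recolored. Again we obtain a proper coloring of $G-v$.
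\end{proof}

The following statement is proved in Section~\ref{sec:main}.

\begin{theorem}\label{thm:template}
Let $n$ be sufficiently large and put $t:=\lfloor n^{1-1/d}/(17d)\rfloor$. Then there is a template with a $t$-weighting $\mu$ such that $\mu(V(H))=n$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:lower}, assuming Theorem~\ref{thm:template}]
For large $n$, Lemma~\ref{lem:blowup} gives $f_k(n)\ge t-1\ge n^{1-1/d}/(18d)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:upper}}\label{sec:upper}

We use a slightly weakened form of Lov\'asz's bound on the size of hypergraph forests~\cite{Lov79}, and include the standard parity proof.

\begin{lemma}[Lov\'asz]\label{lem:forest}
Let $A_1,\dots,A_N$ be $q$-subsets of a finite set $S$. Suppose there are colorings $c_1,\dots,c_N$ of $S$ such that $A_i$ is rainbow under $c_j$ if and only if $i=j$. Then $N\le\binom{|S|}{d}$.
\end{lemma}

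\begin{proof}
Consider vectors over $\mathbb F_2$ indexed by the $d$-subsets of $S$. Let $a_i$ indicate the $d$-subsets of $A_i$, and let $b_j$ indicate the $d$-sets whose set of colors under $c_j$ is $[1,d]$. A rainbow $q$-set has exactly one $d$-subset with color set $[1,d]$, and any other $q$-set has zero or two. Hence $\langle a_i,b_j\rangle=1$ if and only if $i=j$, and so $a_1,\dots,a_N$ are linearly independent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $G$ be a $(k,r)$-graph of order $n$ with $r\ge1$, and put $t:=r+1$. For every vertex $v$ fix a proper coloring $c_v$ of $G-v$. Each color appears at least $t$ times on the neighborhood $N(v)$ under $c_v$. Otherwise we could give $v$ that color after deleting at most $r$ edges.

Let $S\subseteq V(G)$ contain each vertex independently with probability $1/t$. Let $U$ be the set of vertices $v\notin S$ for which $N(v)\cap S$ contains a $q$-set $A_v$ that is rainbow under $c_v$. For every vertex $v$,
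$$\mathbb P(v\in U)\ge\Big(1-\frac1t\Big)\Big(1-\Big(1-\frac1t\Big)^t\Big)^q\ge\frac12\Big(1-\frac1e\Big)^{d+1}.$$
If $u,v\in U$ are distinct, then $A_u$ is not rainbow under $c_v$, because it lies in $N(u)$ and so misses the color $c_v(u)$. Lemma~\ref{lem:forest} gives $|U|\le\binom{|S|}d$. Taking expectations,
$$\frac n2\Big(1-\frac1e\Big)^{d+1}\le\binom nd t^{-d}\le\frac{n^d}{d!\,t^d}.$$
By Stirling's bound, $d!\ge\sqrt{4\pi}\,(d/e)^d\geq\frac{2e}{e-1}(d/e)^d$. It follows that
$$r<t\le\frac{e^2}{e-1}\cdot\frac{n^{1-1/d}}d<\frac{5}{d}\,n^{1-1/d}.\qedhere$$
\end{proof}

\section{Proof of Theorem~\ref{thm:template}}\label{sec:main}

\paragraph*{\textbf{Motivation and overview of the proof.}}
The graph $H$ consists of a core of bounded size and four tree-like parts $V_g$, indexed by $g\in\Z_4$. In every proper coloring, the core sends a rainbow tuple into one of the parts. There it travels down the tree and selects first a test and then a transversal of that test. This gives (T2).

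Almost all tests in $V_g$ have their targets in $V_{g+1}$. Outside the core, the whole structure, including the edges $E_j$, has a proper \emph{default} coloring with colors $1$ and $2$. In it every neighborhood is monochromatic, which is what (T3)(a) asks for. To select a transversal in $V_g$, we leave the default coloring only near $q$ paths of the tree. The resulting conflicts are repaired by giving color $3$ to some probes in $V_{g-1}$. Neither change reaches $V_{g+1}$ or $V_{g+2}$, where the target and its neighbors lie. The core is not bipartite, and its vertices need a few additional small tests.

We pass rainbow tuples along using the edges between consecutive layers of the generalized Mycielski construction over $K_q$. To \emph{link} a tuple $Y=(y_1,\dots,y_q)$ to a disjoint tuple $Y'=(y'_1,\dots,y'_q)$ means to add all edges $y_sy'_{s'}$ with $s\ne s'$. We use two immediate facts about these edges.
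\begin{itemize}
\item If $Y$ is rainbow, they are properly colored if and only if $y'_s$ has the color of $y_s$ for every $s$.
\item If a color is missing from $Y$, they are properly colored when all of $Y'$ receives that color.
\end{itemize}

\medskip
\paragraph*{\textbf{The core.}}
Given a graph with tuples $R_g$ $(g\in\Z_4)$, a \emph{$g$-coloring} is a proper coloring in which $R_g$ is rainbow and each $R_{g'}$ with $g'\neq g$ is monochromatic in a color other than $2$.

\begin{lemma}[Core]\label{lem:core}
There is a graph $F$ with disjoint tuples $R_g$ $(g\in\Z_4)$ such that the following hold.
\begin{enumerate}
\item[(i)] In every proper coloring of $F$, some $R_g$ is rainbow.
\item[(ii)] For all $x\in V(F)$ and $g\in\Z_4$, some $g$-coloring gives $x$ color $1$.
\item[(iii)] For every $x\in V(F)$ there are an index $g(x)\in\Z_4$, a $g(x)$-coloring, and a set $K\subseteq V(F)\setminus R_{g(x)}$ containing $x$, such that no vertex of $K$ has color $2$, while every vertex outside $K$ with a neighbor in $K$ has color $2$.
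\end{enumerate}
\end{lemma}

\begin{proof}
We use a variant of Haj\'os's construction. Start with a clique on $q+1\ge4$ \emph{initial} vertices, four of which are named $z_g$ $(g\in\Z_4)$. Delete the four edges $z_gz_{g+1}$. For each $g$, add a clique $Q_g$ of $q-1$ new vertices, all adjacent to $z_g$, and let $Z_g$ be a tuple listing $Q_g\cup\{z_{g+1}\}$. Finally, add tuples $P_g$ and $R_g$ of new vertices, link $Z_g$ to $P_g$, and link $P_g$ to $R_g$.

In a proper coloring two initial vertices share a color, and they must be $z_g$ and $z_{g+1}$ for some $g$. Then $Z_g$ is rainbow, and hence so are $P_g$ and $R_g$. This proves (i).

Given $g$, the following steps always produce a $g$-coloring.
\begin{enumerate}
\item Color the initial vertices so that $z_g,z_{g+1}$ is the only pair with equal colors.
\item Color each $Q_{g'}$ bijectively with the colors other than that of $z_{g'}$.
\item Copy the colors of the rainbow tuple $Z_g$ to $P_g$ and $R_g$. For $g'\ne g$, give all of $P_{g'}$ the color of $z_{g'}$, which is missing from $Z_{g'}$.
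\item For $g'\ne g$, give all of $R_{g'}$ one color that differs from $2$ and from the color of $z_{g'}$.
\end{enumerate}
For (ii), suppose first that $x\in R_{g'}$ with $g'\ne g$. Then we give $z_{g'}$ a color other than $1$, and use color $1$ on $R_{g'}$. Any other vertex $x$ is colored in the first three steps, and we permute the colors before step (4) so that $x$ has color $1$.

For (iii), if $x$ is initial, choose $g$ with $x\notin\{z_g,z_{g+1}\}$. Otherwise choose $g$ with $x\in Q_{g+2}\cup P_{g+2}\cup R_{g+2}$. Put $g(x):=g$, and carry out the four steps with color $2$ on $z_g$ and $z_{g+1}$. If $x\in Q_{g+2}$, we can avoid color $2$ on $x$ because $q-1\ge2$. In all other cases $x$ avoids color $2$ automatically. Let $D:=\{z_g,z_{g+1}\}\cup Q_g\cup P_g\cup R_g$, and let $K$ consist of the vertices outside $D$ whose color is not $2$. Every edge leaving $D$ does so at $z_g$ or $z_{g+1}$, so $K$ is as required.
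\end{proof}

\paragraph*{\textbf{The tests.}}
For a real number $a\geq1$, let $\langle a\rangle$ be the least integer that is at least $a$ and congruent to $1$ modulo $d$. Put
$$m:=\langle n^{1/d}\rangle,\qquad\delta:=\frac1{3d},\qquad m_l:=\langle m^{1-\delta^l}\rangle\quad(l=1,2,3),\qquad h:=\lceil3\log n\rceil.$$
Note that $m_1\le m_2\le m_3\le m$. The elements of $\Gamma:=[0,h]\times[0,q]^4$ are called \emph{codes}. For an integer $p\geq0$, let $\sigma(p):=2$ if $p$ is even and $\sigma(p):=1$ if $p$ is odd. For a code $\gamma$ with first entry $p$, put $\sigma(\gamma):=\sigma(p)$.

The set $J$ is the disjoint union of sets $J_g$ $(g\in\Z_4)$, whose members are listed below. Besides its color $\alpha_j$, each test $j\in J_g$ has a \emph{size} $m(j)$ and a fixed $g$-coloring $\varphi_j$ of $F$. In the table, $x$ ranges over $V(F)$ and $\gamma$ over $\Gamma$, while $\beta\in\{1,2\}$ and $\varepsilon\in\{0,1\}$.

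\begin{center}
\begin{tabular}{llll}
\toprule
test $j\in J_g$ & $\alpha_j$ & $m(j)$ & the $g$-coloring $\varphi_j$\\
\midrule
$\tA(x)$, where $g(x)=g$ & $2$ & $m_1$ & is the one from Lemma~\ref{lem:core}(iii)\\
$\tB(x,\gamma)$, where $g(x)=g+1$ & $3-\sigma(\gamma)$ & $m_2$ & gives $x$ color $1$\\
$\tC(x,\gamma)$, where $g(x)=g+2$ & $3-\sigma(\gamma)$ & $m_3$ & gives $x$ color $1$\\
$\tI(g,\gamma)$ & $3-\sigma(\gamma)$ & $m_1$ & gives $R_{g+1}$ color $1$\\
$\tM(g,\beta,\varepsilon)$ & $3-\beta$ & $m$ & is arbitrary\\
\bottomrule
\end{tabular}
\end{center}

These colorings exist by Lemma~\ref{lem:core}. We add fewer than $d$ \emph{padding} tests to each $J_g$ so that $|J_g|\equiv1\pmod d$. They have $\alpha_j=1$, size $m_1$, and an arbitrary $g$-coloring $\varphi_j$. In total there are $O(\log n)$ tests, of which exactly $16$ are of kind $\tM$.

\medskip
\paragraph*{\textbf{The trees.}}
A \emph{selector} with $N$ leaves is a rooted tree with $N$ leaves and depth at most $\lceil\log_qN\rceil$ in which every non-leaf has exactly $q$ children. It exists whenever $N\equiv1\pmod d$: start with a single node, and repeatedly give $q$ children to a leaf of least depth.

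For $g\in\Z_4$ we build a rooted tree $\mathcal T_g$ in three steps.
\begin{enumerate}
\item Take a selector with leaves $v_j$ $(j\in J_g)$.
\item Give each $v_j$ exactly $q$ children. Make its $s$th child the root of a new selector, which has $m(j)$ leaves if $s\ne\alpha_j$ and is a single node if $s=\alpha_j$.
\item Below each leaf of these new selectors attach a path of two or three new nodes, chosen so that the depth $p$ of its last node satisfies $\sigma(p)=\alpha_j$. This last node is a \emph{terminal}.
\end{enumerate}
For large $n$ the depth of $\mathcal T_g$ is at most $h$. The non-leaves of the selectors in steps (1) and (2) are the \emph{choice nodes}. In particular, $v_j$ is not a choice node. The children of every node are numbered $1,2,\dots$.

The node $v_j$ and its descendants are \emph{owned} by $j$. The $s$th child of $v_j$ and its descendants have \emph{branch} $s$, and all nodes not covered by this rule have branch $0$. Every terminal owned by $j$ lies at least three levels below $v_j$.

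\medskip
\paragraph*{\textbf{The graph and its probes.}}
Start with $F$. For each node $v$ of each tree add a \emph{bag} of new vertices. It consists of a tuple $Y_v$ and, if $v$ is a choice node, one further vertex $w_v$. Add edges as follows.
\begin{itemize}
\item Link $R_g$ to the tuple of the root of $\mathcal T_g$.
\item If $u$ is a child of a node $v$ that is not a choice node, link $Y_v$ to $Y_u$.
\item If $u$ is the $c$th child of a choice node $v$, take $Y_v$, replace its $c$th entry by $w_v$, and link the resulting tuple to $Y_u$.
\end{itemize}
Each bag is an independent set. A vertex $y$ in the bag of $v$ inherits the depth, branch and owner (if any) of $v$. Its \emph{code} is the element of $\Gamma$ that lists
\begin{center}
the depth of $v$,\quad the branch of $v$,\quad the number of $v$,\quad the number of the parent of $v$,\quad the position of $y$ in $Y_v$.
\end{center}
Undefined entries, including the position of $w_v$, are $0$. The \emph{default color} $\sigma(y)$ of $y$ is $\sigma(p)$, where $p$ is its depth. All vertices of $F$ have default color $1$.

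For each terminal $v$ with owner $j\in J_g$ and branch $s$, we put one vertex of $Y_v$ into $X_{j,s}$, namely the one in the position at which $R_g$ has color $s$ under $\varphi_j$. Thus $|X_{j,\alpha_j}|=1$, and $j$ has $d\,m(j)+1$ probes and $m(j)^d$ transversals.

\medskip
\paragraph*{\textbf{The targets.}}
Put $T_{\tA(x)}:=\{x\}$ for $x\in V(F)$. A vertex $y$ with code $\gamma$ in a bag of $\mathcal T_{g+1}$ is placed in a target by the first of the following rules that applies.
\begin{enumerate}
\item[(R1)] If $y$ is owned by $\tA(x)$, it goes to the target of $\tB(x,\gamma)$.
\item[(R2)] If $y$ is owned by $\tB(x,\gamma')$ for some $\gamma'$, it goes to the target of $\tC(x,\gamma)$.
\item[(R3)] If $y$ is not a probe, it goes to the target of $\tI(g,\gamma)$.
\item[(R4)] Otherwise $y$ goes to the target of $\tM(g,\sigma(y),\varepsilon)$, where $\varepsilon=1$ if $y$ has branch $3$, and $\varepsilon=0$ if not.
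\end{enumerate}
In each case the receiving test belongs to $J_g$. Let $V_g$ be the union of the bags of $\mathcal T_g$. If the target of some $j\in J_g$ is still empty, we let it consist of a new isolated \emph{dummy} vertex with default color $3-\alpha_j$, which we add to $V_{g+1}$. This completes the construction of $H$. Two properties follow directly from it.
\begin{enumerate}
\item[(P1)] If $j\in J_g$, then $X_j\subseteq V_g$. Moreover $T_j\subseteq V_{g+1}$, unless $j$ is of kind $\tA$.
\item[(P2)] All vertices of $X_j$ have default color $\alpha_j$, and all vertices of $T_j$ have default color $3-\alpha_j$. The ends of every edge in $E(H)\setminus E(F)$ also have different default colors.
\end{enumerate}

\begin{claim}\label{cl:T12}
Conditions \textup{(T1)} and \textup{(T2)} hold.
\end{claim}

\begin{proof}
No edge of $H$ joins two different parts $V_g$, or a probe to the core. So by (P1), each $E_j$ is disjoint from $E(H)$. Since different tests have different probes, a common edge of $E_j$ and $E_{j'}$ with $j\ne j'$ would join $X_j\cap T_{j'}$ to $X_{j'}\cap T_j$. For $j\in J_g$ and $j'\in J_{g'}$ this forces $g=g'+1$ and $g'=g+1$, which is impossible in $\Z_4$. This proves (T1).

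Now take a proper coloring of $H$. By Lemma~\ref{lem:core}(i), some $R_g$ is rainbow. Call a node $v$ of $\mathcal T_g$ \emph{good} if $Y_v$ has the same sequence of colors as $R_g$. The root is good, and so are all children of a good node that is not a choice node. If $v$ is a good choice node, then $w_v$ has the color of the $c$th entry of $Y_v$ for some $c$, and the $c$th child of $v$ is good. Hence some $v_j$ is good, and there is a good terminal in each of the $q$ branches below it. The probes of these terminals occupy $q$ different positions in their tuples, so they form a rainbow transversal.
\end{proof}

\paragraph*{\textbf{Selecting a transversal.}}
To verify (T3), fix $g\in\Z_4$, a test $i\in J_g$, and a transversal $(x_1,\dots,x_q)$ of $i$. We first color $H$, and then take care of the additional edges of $H_i$.

\begin{claim}\label{cl:sparse}
The coloring $\varphi_i$ extends to a proper coloring $\psi_0$ of $H$ with the following properties, where a vertex $y\notin V(F)$ is called \emph{displaced} if $\psi_0(y)\ne\sigma(y)$.
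\begin{enumerate}
\item[(i)] All displaced vertices lie in bags of $\mathcal T_g$. We have $\psi_0(x_s)=s$ for all $s$, and no probe other than $x_1,\dots,x_q$ is displaced.
\item[(ii)] A displaced vertex owned by a test $j\ne i$ lies in the bag of $v_j$ or of a child of $v_j$.
\item[(iii)] No two displaced vertices have the same code.
\end{enumerate}
\end{claim}

\begin{proof}
Give default colors to the dummy vertices and to $V_{g'}$ for all $g'\ne g$. This is compatible with $\varphi_i$, since the root bag of $\mathcal T_{g'}$ gets color $2$ and $R_{g'}$ avoids that color.

Call a node of $\mathcal T_g$ \emph{active} if it lies on the path from the root to one of the terminals containing $x_1,\dots,x_q$. These paths coincide down to $v_i$, where they split into its $q$ branches. Thus an active choice node has exactly one active child, and all children of any other active node are active.

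Let $(\pi_1,\dots,\pi_q)$ be the sequence of colors of $R_g$ under $\varphi_i$. We color the bags of $\mathcal T_g$ from the root downwards.
\begin{itemize}
\item If $v$ is active, color $Y_v$ with $(\pi_1,\dots,\pi_q)$. If $v$ is also a choice node, and its active child has number $c$, give $w_v$ color $\pi_c$.
\item If $v$ is inactive and is child number $c'$ of an active node, give its whole bag color $\pi_{c'}$. The parent is a choice node whose active child has a different number, so $\pi_{c'}$ is missing from the tuple linked to $Y_v$.
\item If $v$ and its parent are both inactive, then the bag of the parent is monochromatic. Give the bag of $v$ its default color, unless the bag of the parent has that color, in which case use color $3$.
\end{itemize}
This coloring is proper, and $\psi_0(x_s)=s$ by the choice of the probes.

Suppose that a node, its parent and its grandparent are all inactive. Then the bag of the parent has its own default color or color $3$, so the bag of the node gets its default color. Hence a displaced vertex belongs to an active node, or to a child or grandchild of one. This gives (ii), since no node owned by $j\ne i$ is active. It also gives (i), since the parent and grandparent of a terminal have only one child each, and so are active only if the terminal is.

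For (iii), suppose that displaced vertices with the same code lie in the bags of $u$ and $u'$. As the code records the position within a bag, it suffices to show $u=u'$. At depth $0$ or $1$ this follows from the number of the node. At larger depth, the grandparents of $u$ and $u'$ are both active and have equal depth. Distinct active nodes of equal depth lie in distinct branches below $v_i$, whereas $u$ and $u'$ have the same branch. So the grandparents coincide, and the two numbers recorded in the code give $u=u'$.
\end{proof}

\begin{claim}\label{cl:missing}
Under $\psi_0$, no target $T_j$ contains both a vertex of color $\alpha_j$ and a vertex of color $3$.
\end{claim}

\begin{proof}
This is trivial for targets with one vertex. In any other target, two such vertices would both be displaced, by (P2). The vertices in a target of kind $\tB$, $\tC$ or $\tI$ share a code, so Claim~\ref{cl:sparse}(iii) rules this out. In a target of kind $\tM$, the displaced vertices are among $x_1,\dots,x_q$, and $x_s$ has both color $s$ and branch $s$. By (R4), all of them have color $3$ if $\varepsilon=1$, and none of them does if $\varepsilon=0$.
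\end{proof}

Call a test $j\ne i$ \emph{disturbed} if $T_j$ contains a vertex of color $\alpha_j$ under $\psi_0$. By (P1), (P2) and Claim~\ref{cl:sparse}(i),
\begin{equation}\label{eq:disturbed}
\text{every disturbed test lies in $J_{g-1}$ or has the form $\tA(x)$ with $\varphi_i(x)=2$.}
\end{equation}
Let $\psi$ be obtained from $\psi_0$ by recoloring all probes of all disturbed tests with color $3$. The set $X_i$ is not recolored, so it has the colors prescribed in (T3).

\begin{claim}\label{cl:proper}
The coloring $\psi$ is proper on $H_i$.
\end{claim}

\begin{proof}
We first show that the target of a disturbed test contains no recolored vertex. Let $y$ be a probe of a disturbed test $j$, and let $y\in T_{j'}$. If $j\in J_{g-1}$, then $T_{j'}\subseteq V_{g-1}$ contains no displaced vertex. If $j=\tA(x)$, then by (R1) all vertices of $T_{j'}$ are owned by $j$ and have the same depth as $y$. They lie at least three levels below $v_j$, so none of them is displaced, by Claim~\ref{cl:sparse}(ii). In both cases $j'$ is not disturbed.

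Next consider the edges of $H$. The neighbors in $H$ of a recolored probe of $j$ lie in the bag of the parent of a terminal, at least two levels below $v_j$. They are neither displaced nor recolored, so they do not have color $3$. Hence $\psi$ is proper on $H$.

Finally, consider $E_j$ with $j\ne i$. If $j$ is not disturbed, then all of $X_j$ has color $\alpha_j$, and this color is absent from $T_j$ before and after the recoloring. If $j$ is disturbed, then all of $X_j$ has color $3$, and this color is absent from $T_j$ by Claim~\ref{cl:missing} and the first paragraph.
\end{proof}

\begin{claim}\label{cl:shield}
The coloring $\psi$ satisfies \textup{(T3)(b)} if $i$ is of kind $\tA$, and \textup{(T3)(a)} otherwise.
\end{claim}

\begin{proof}
\textbf{Case 1.} $i=\tA(x)$.
Here $\alpha_i=2$, and we take $K$ from Lemma~\ref{lem:core}(iii). Only the $H_i$-neighbors of $K$ outside $F$ remain to be checked. As $K$ is disjoint from $R_g$, such a neighbor either lies in the root bag of some $\mathcal T_{g'}$ with $g'\ne g$, or is a probe of $\tA(x')$ for some $x'\in K\setminus\{x\}$. Those root bags have color $2$. So do those probes, since $\varphi_i(x')\ne2$ means that $\tA(x')$ is not disturbed.

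\smallskip
\textbf{Case 2.} $i$ is not of kind $\tA$.
Let $y\in T_i\subseteq V_{g+1}$, and let $y'$ be either $y$ itself or an $H_i$-neighbor of $y$. By (P2), it suffices to show that $y'$ has its default color under $\psi$.

The edges of $E_i$ are absent from $H_i$. So the $H_i$-neighbors of $y$ are its neighbors in $H$ and, if $y$ is a probe of some test $j$, the vertices of $T_j$. Therefore $y'\in V(F)\cup V_{g+1}\cup V_{g+2}$. The indices $g-1,g,g+1,g+2$ are distinct. By Claim~\ref{cl:sparse}(i) and~\eqref{eq:disturbed}, every vertex of $V_{g+1}\cup V_{g+2}$ thus has its default color, except possibly the probes of tests of kind $\tA$.

We may hence assume that $y'\in\{x\}\cup X_{\tA(x)}$ for some $x\in V(F)$. It is enough to show that $\varphi_i(x)=1$, for then $x$ has its default color and $\tA(x)$ is not disturbed. One of the following must occur.
\begin{itemize}
\item The vertex $y$ is in the root bag of $\mathcal T_{g+1}$, and $y'=x\in R_{g+1}$. The root has no owner, so $i$ is of kind $\tI$ by (R3).
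\item The vertex $y$ is owned by $\tA(x)$. Then $i=\tB(x,\gamma)$ for some $\gamma$, by (R1).
\item We have $y'\in X_{\tA(x)}$, and $y$ is a probe of the test whose target contains $y'$. That test has the form $\tB(x,\gamma')$ by (R1), so $i=\tC(x,\gamma)$ for some $\gamma$, by (R2).
\end{itemize}
In each case $\varphi_i(x)=1$ by the table of tests.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:template}]
By Claims~\ref{cl:T12}, \ref{cl:proper} and~\ref{cl:shield}, we have constructed a template. It remains to find the weighting. Since $m_3\log n=o(m)$, the number of probes is
$$16(dm+1)+O(m_3\log n)=(16+o(1))dm.$$
A selector has fewer non-leaves than leaves, so each test $j$ owns $O(m(j))$ vertices, and $|V(H)|=O(m)$.

Give weight $t$ to the probes and to the vertices of $F$, and weight $\lceil\sqrt t\,\rceil\le t$ to all other vertices. As $|V(F)|=O(1)$, the total weight is
$$(16+o(1))dmt+O(t)+O(m\sqrt t)=\Big(\frac{16}{17}+o(1)\Big)n.$$
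This is less than $n$ for large $n$. Increase the weight of one probe of a test of kind $\tM$ until the total is exactly $n$, and call the result $\mu$. By (R4), this probe also lies in a target of kind $\tM$.

Condition~\eqref{eq:capacity} reads $\mu(T_j)\le m(j)^d$. We have
$$t\le m^{d-1},\qquad m_1^d\ge m^{d-1/3},\qquad m_2^d\ge m^{d-\delta/3},\qquad m_3^d\ge m^{d-\delta^2/3}.$$
A target consisting of a core vertex or a dummy vertex has weight at most $t\le m_1^d\le m(j)^d$. For the other targets and large $n$, rules (R1)--(R4) give
\begin{align*}
\text{kind }\tB:\quad&\mu(T_j)=O(m_1t)=O(m^{d-\delta})\le m_2^d,\\
\text{kind }\tC:\quad&\mu(T_j)=O(m_2t\log n)=O(m^{d-\delta^2}\log n)\le m_3^d,\\
\text{kind }\tI:\quad&\mu(T_j)=O(m\sqrt t)=O(m^{(d+1)/2})=O(m^{d-1/2})\le m_1^d,\\
\text{kind }\tM:\quad&\mu(T_j)\le n\le m^d.
\end{align*}
The third line uses $d\ge2$. Thus $\mu$ is a $t$-weighting of total weight $n$.
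\end{proof}

\section{Concluding remarks}\label{sec:conc}

Theorems~\ref{thm:lower} and~\ref{thm:upper} determine $f_k(n)$ within a factor of $90$ for every $k\ge4$ and all large $n$. We have not optimized either constant, and our arguments do not give an asymptotic formula.

\begin{problem}
Does $f_k(n)/n^{1-1/(k-2)}$ converge as $n\to\infty$? If so, what is the limit for $k=4$?
\end{problem}

The graphs constructed here are large and have large degrees. They do not answer the question of Skottova and Steiner~\cite{SS} on the existence of a $6$-regular $(4,1)$-graph; see~\cite{Ferudun} for partial results on it.

\end{document}
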